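# The sharp exponents in the quantitative Lévy–Gromov and Obata theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** On an essentially non-branching CD(N−1,N) space, a set with Lévy–Gromov deficit δ is within $C\delta^{1/N}$ of a metric ball. A function with Lichnerowicz deficit δ is within $C\delta^{\min\{1/2,1/N\}}$ of the normalized cosine of a distance function. Both exponents are optimal, and for integer N they are optimal already on smooth manifolds. This answers questions of Cavalletti–Maggi–Mondino and Cavalletti–Mondino–Semola. The estimate for sets also holds, with the same optimal exponent, for the isoperimetric inequality of Brendle and Balogh–Kristály.

## 1. Introduction

Let $N>1$ be real, and let $(X,d,m)$ be an essentially non-branching metric measure space with $\operatorname{supp}m=X$. We consider two cases.

- **Case (+).** $X$ is CD(N−1,N) and $m(X)=1$. Put $\sigma(t)=\sin^{N-1}t\,/\int_0^\pi\sin^{N-1}$ on $[0,\pi]$, $d\sigma=\sigma\,dt$, and $V(r)=\int_0^r\sigma$.
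- **Case (0).** $X$ is CD(0,N) and $\theta=\lim_{R\to\infty}m(B_R(x))/R^N>0$. Put $V(r)=\theta r^N$.

These include closed $N$-manifolds with $\mathrm{Ric}\ge N-1$ and normalized volume, and complete $N$-manifolds with $\mathrm{Ric}\ge0$ and Euclidean volume growth.

Let $r_v=V^{-1}(v)$ and $I(v)=V'(r_v)$. The perimeter of a set of finite measure satisfies
$$P(E)\ge I(m(E)).\tag{1.1}$$
In case (+) this is the Lévy–Gromov inequality, proved in this generality in [CM1, CM2]. In case (0) it is due to Brendle [B] and Balogh–Kristály [BK]; see [CMa] for the perimeter form. Define
$$\delta(E)=\frac{P(E)}{I(m(E))}-1.$$
In case (+), call a Lipschitz function $u$ *normalized* if $\int u\,dm=0$ and $\int u^2dm=1$. Its Lichnerowicz deficit is
$$\delta(u)=\int|\nabla u|^2dm-N\ge0,$$
where $|\nabla u|$ is the slope.

### Previous results

In case (+), Cavalletti, Maggi and Mondino [CMM] proved that for every $E$ of measure $v$ there is a point $o$ with
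$$m(E\,\Delta\,B_{r_v}(o))\le C(N,v)\,\delta(E)^\eta,\qquad \eta=\frac N{N^2+2N-1}.\tag{1.2}$$
On smooth manifolds they obtained $\eta=N/(N^2+N-1)$. Cavalletti, Mondino and Semola [CMS] proved that for every normalized $u$ there is $o$ with
$$\|u-\sqrt{N+1}\cos d(o,\cdot)\|_{L^2(m)}\le C(N)\,\delta(u)^{1/(6N+4)}.\tag{1.3}$$
Both papers raise the problem of the sharp exponent, and both remark that even formulating a conjecture is challenging. They leave open whether the exponent must tend to zero as $N\to\infty$.

The later sharp estimates of Fathi–Gentil–Serres [FGS] and Fathi–Violo [FV] concern the distribution $u_\#m$, and do not compare $u$ with a function of the distance.

In case (0), equality in (1.1) was characterized in [B, APPS] and, for bounded sets in the present generality, by Cavalletti and Manini [CMa]. I know of no quantitative estimate valid on this whole class. On $\mathbb R^n$, on $S^n$ and on a fixed convex cone, the sharp exponent is $1/2$ [FMP, BDF, FI].

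### New results

**Theorem 1.** There are $c_N,C_N>0$, depending only on $N$, with the following property. In either case, let $E$ be a Borel set with $0<v=m(E)<m(X)$ and $\delta(E)\le c_N$. Then there is $o\in X$ such that
$$m(E\,\Delta\,B_{r_v}(o))\le C_N\,v\,\delta(E)^{1/N}.$$

In particular, (1.2) holds with $\eta=1/N$, since it is trivial for large deficits. Adjusting the radius also shows, with no smallness assumption, that some ball $B$ with $m(B)=m(E)$ satisfies $m(E\Delta B)\le C_N'\,m(E)\,\delta(E)^{1/N}$.

**Theorem 2.** In case (+), for every normalized $u$ there is $o\in X$ such that
$$\|u-\sqrt{N+1}\cos d(o,\cdot)\|_{L^2(m)}\le C_N\,\delta(u)^{\min\{1/2,\,1/N\}}.$$

**Theorem 3.** (a) For every real $N>1$, the exponents in Theorem 1 (in both cases) and in Theorem 2 are optimal.

(b) Let $N=n\ge2$ be an integer and let $v\in(0,1)$. For each small $\varepsilon>0$ there are a smooth closed $n$-manifold with $\sec\ge1$, a set $E$ of normalized volume $v$, and a normalized $u$ such that
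$$\delta(E)+\delta(u)\le C\varepsilon^n,\qquad \inf_{x,r}m(E\Delta B_r(x))\ge c\varepsilon,\qquad \inf_{x,\,a\in\mathbb R}\|u-a\cos d(x,\cdot)\|_2\ge c\varepsilon .$$
Here $c,C>0$ depend only on $n$ and $v$. The assertions about $E$ also hold on smooth complete manifolds with $\sec\ge0$, with a fixed $\theta>0$ and $c\le m(E)\le C$.

So the dependence of the exponent on the dimension cannot be avoided, even on smooth manifolds and even when the radius is free.

### Method

Cavalletti and Manini [CMa] transport $E$ onto a very large ball and show that most of the resulting needles are almost optimal. They then observe that, for an exact optimizer, the ball about an extremum point of the limiting Kantorovich potential carries no perimeter of $E$, and therefore lies in $E$.

When the deficit is positive the extremum point is useless, because $E$ may have small distant pieces. We replace it by a sublevel set $A\subset E$ of the potential whose measure is the deficit. The key estimate (Proposition 7) bounds the perimeter of $E$ in the neighborhoods of $A$.

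For Theorem 2, the main difficulty in [CMS] is that the amplitude of $u$ may vary from needle to needle. We remove it by showing that $\sqrt{u^2+|\nabla u|^2}$ is constant up to $C\sqrt{\delta(u)}$ in $L^2$. Both proofs use the direction of the transport along each needle.

Until Section 6, $c$ and $C$ denote positive constants depending only on $N$. We write $p=N/(N-1)$.

## 2. Tools

The space $X$ is proper and geodesic. In case (+) its diameter is at most $\pi$. If $P(E)<\infty$, then $P(E;\cdot)$ is a finite Borel measure [Mi]. We use (1.1) and the following standard facts.

**Bishop–Gromov [S].**
$$r\mapsto m(B_r(x))/V(r)\ \text{ is nonincreasing and at least }1.\tag{2.1}$$
Hence $m$ is doubling with constant $2^N$, and $r\mapsto m(B_r(x))$ is locally Lipschitz on $(0,\infty)$.

**Coarea and cutting [Mi, A].** For Lipschitz $u$ and Borel $\phi\ge0$,
$$\int\phi(s)P(\{u>s\})\,ds\le\int\phi(u)|\nabla u|\,dm.\tag{2.2}$$
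If $E$ has finite measure and perimeter, then for a.e. $r$,
$$P(E\cap B_r(x))\le P(E;B_r(x))+\tfrac{d}{dr}m(E\cap B_r(x)).\tag{2.3}$$

**Relative isoperimetry.** The local Poincaré inequality [R] gives, by relaxation,
$$\min\{m(B_r(x)\cap E),\,m(B_r(x)\setminus E)\}\le C\,r\,P(E;B_{3r}(x)).\tag{2.4}$$

**Localization** ([K, CM1, CM3]; see [CMa, §§2.3–2.4]). Let $f$ be bounded, with bounded support and $\int f\,dm=0$. Let $-\varphi$ be a 1-Lipschitz Kantorovich potential for the $L^1$ transport of $f_+m$ to $f_-m$. There is a set $T$, with $f=0$ a.e. outside $T$, which is partitioned up to a null set into unit-speed minimizing geodesics $\gamma_\alpha$, called needles. Along each needle $\varphi$ increases with slope one. Moreover
$$m|_T=\int m_\alpha\,dq(\alpha),\qquad m_\alpha=(\gamma_\alpha)_\#(h_\alpha\,dt),\qquad \int f\,dm_\alpha=0 .$$
The density $h_\alpha$ is positive in the interior of its interval and satisfies
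$$\big(h_\alpha^{1/(N-1)}\big)''+K\,h_\alpha^{1/(N-1)}\le0\tag{2.5}$$
in distributions, where $K=1$ in case (+) and $K=0$ in case (0).

The construction also gives, for a.e. $\alpha$, the *orientation inequality*
$$\int_{\{\varphi\le s\}}f\,dm_\alpha\ge0\qquad\text{for all }s.\tag{2.6}$$
Indeed, an optimal plan is concentrated on pairs $(x,y)$ on a common needle with $\varphi(y)-\varphi(x)=d(x,y)$. Let $U$ be the part of $\{\varphi\le s\}$ covered by a measurable family of needles. Then $y\in U$ implies $x\in U$, so $\int_Uf_-\,dm\le\int_Uf_+\,dm$. Since the family is arbitrary, (2.6) follows for rational $s$, and then for all $s$ by continuity.

Finally, Fatou's lemma gives, for open $U$,
$$P(E;U)\ge\int P_\alpha(E;U)\,dq(\alpha)\tag{2.7}$$
(see [CMa, §3]). Here $P_\alpha$ is the perimeter on the weighted needle. When it is finite, $E_\alpha=\gamma_\alpha^{-1}(E)$ agrees a.e. with a locally finite union of intervals in the open parameter interval. In that case $P_\alpha(E;\cdot)$ has an atom of mass $h_\alpha(t)$ at each interior boundary point $t$ of $E_\alpha$, and no other mass.

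## 3. Needles in positive curvature

This section concerns case (+). A direct computation shows that $(I^p)'(V(r))$ is a positive constant times $\cos r$. So $I^p$ is concave on $[0,1]$, and $c\le(I^p)'\le C$ on $[0,1/3]$. Also $V(r+s)-V(r)\ge V(s)\ge cs^N$ when $r+s\le\pi$, so $V^{-1}$ is $1/N$-Hölder.

Part (a) of the next lemma is a one-dimensional form of the Bérard–Besson–Gallot inequality [BBG]; compare [CMS].

**Lemma 4.** Let $h>0$ be a probability density on $(0,D)$ satisfying (2.5) with $K=1$. Put $\varepsilon=\pi-D\ge0$, $W(t)=\int_0^th$ and $\rho=V^{-1}\circ W$.

(a) We have $h\ge(1+c\varepsilon^N)I(W)$. Consequently $\rho$, which pushes $h\,dt$ forward to $d\sigma$, satisfies $\rho'\ge1+c\varepsilon^N$ and $t\le\rho(t)\le t+\varepsilon$.

(b) Suppose $0<w=W(t_*)\le2/3$ and $h(t_*)\le(1+\eta)I(w)$, where $0\le\eta\le c$. Then
$$t_*-t\ge V^{-1}(w)-C\,(W(t)+\eta w)^{1/N}\qquad(0\le t\le t_*).$$

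*Proof.* Fix $t_*\in(0,D)$ and put $w=W(t_*)$. By Sturm comparison, $h^{1/(N-1)}$ lies below a sinusoid touching it at $t_*$. Thus there are $k>0$ and $a$, with $[a,a+D]\subset[0,\pi]$, such that
$$h(t)\le k\,\sigma(t+a)\quad\text{on }(0,D),\qquad\text{with equality at }t_*.\tag{3.1}$$
Put $z=V(t_*+a)$. Integrating (3.1) gives
$$kz\ge w,\qquad k(1-z)\ge1-w,\qquad k\ge(1-V(\varepsilon/2))^{-1}.$$
By the first two inequalities, $z$ is a convex combination of $w$, $0$ and $1$ in which $w$ has weight $1/k$. Hence $I(z)^p\ge I(w)^p/k$, and
$$h(t_*)=kI(z)\ge k^{1/N}I(w).$$
This proves (a), because $\rho'=h/I(W)$, $\rho(0)=0$ and $\rho(D)=\pi$.

Under the hypothesis of (b) we get $k\le1+C\eta$. Therefore $z\ge(1-C\eta)w$ and $kz\le w+k-1\le w+C\eta$.

We claim that $kz\le(1+C\eta)w$. This is clear if $w\ge1/4$. If $w<1/4$, then $z\le1/3$. Since $I(z)\le(1+\eta)I(w)$, the bounds on $(I^p)'$ give $z-w\le C\eta w$, and the claim follows.

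Integrating (3.1) over $[t,t_*]$ now yields
$$V(t+a)\le W(t)+kz-w\le W(t)+C\eta w.$$
So $t+a\le C(W(t)+\eta w)^{1/N}$. On the other hand, $t_*+a=V^{-1}(z)\ge V^{-1}(w)-C(\eta w)^{1/N}$. Subtracting proves (b). ∎

The next lemma uses the antipodal argument of [CMM]. We keep the error separately for each needle.

**Lemma 5.** Let $\gamma_\alpha:[0,\pi-\varepsilon_\alpha]\to X$ be unit-speed geodesics along which one 1-Lipschitz function $\varphi$ increases with slope one. There is $o\in X$ such that
$$|d(o,\gamma_\alpha(t))-t|\le C\varepsilon_\alpha\qquad\text{for all }\alpha,t.$$

*Proof.* Suppose that $d(x,y)\ge\pi-\varepsilon$ and $d(x',y)\ge\pi-\varepsilon$. We claim that $r=d(x,x')/2\le C\varepsilon$. We may assume $r>0$ and $\varepsilon<\pi/2$. The balls $B_r(x)$, $B_r(x')$ and $B_{\pi-\varepsilon-r}(y)$ are disjoint. By (2.1),
$$2V(r)\le V(r+\varepsilon)\le(1+\varepsilon/r)^NV(r),$$
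which proves the claim.

Let $x_\alpha$ and $y_\alpha$ be the initial and final points of $\gamma_\alpha$. Since $\varphi$ is 1-Lipschitz,
$$d(x_\alpha,y_\beta)+d(x_\beta,y_\alpha)\ge2\pi-\varepsilon_\alpha-\varepsilon_\beta .$$
Hence both $x_\alpha$ and $x_\beta$ are at distance at least $\pi-\varepsilon_\alpha-\varepsilon_\beta$ from $y_\beta$. It follows that $d(x_\alpha,x_\beta)\le C(\varepsilon_\alpha+\varepsilon_\beta)$. Take $o$ to be a limit point of $x_{\beta_j}$, where $\varepsilon_{\beta_j}\to\inf_\beta\varepsilon_\beta$. ∎

## 4. Proof of Theorem 1

In Steps 1–4 we assume that $v\le1/2$ in case (+), and that $E$ is bounded in case (0).

Rescale $d$ and $m$, and accordingly $V$ and $I$, so that $m(E)=1$ and $r_v=1$. Then $V(1)=1$, the function $I$ is increasing on $[0,1]$, and
$$cr^{N-1}\le V'(r)\le Cr^{N-1}\qquad(0\le r\le1).$$
In case (0) we now have $V(r)=r^N$ and $I(w)=Nw^{1/p}$. Fix a number $\delta$ with $\delta(E)<\delta\le c$, where $c$ is small.

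### Step 1. Localization

In case (+) let $B=X$. In case (0) let $B=B_R(x_0)\supset E$, with $x_0\in E$ and $R$ large. Put $M=m(B)\ge2$ and localize
$$f=1_E-1_B/M.$$
Discard the needles with $m_\alpha(E)=0$. Normalize the others so that $m_\alpha(E)=1$. Then $m_\alpha(B)=M$, and $q$ is a probability measure.

Shorten each needle to the smallest interval carrying $m_\alpha|_B$, and parametrize it by $(0,D_\alpha)$. Its total mass is then some $M_\alpha\ge M$, and (2.6) and (2.7) remain valid. Let
$$W_\alpha(t)=\int_0^th_\alpha,\qquad J_\alpha=h_\alpha\circ W_\alpha^{-1},\qquad \ell_\alpha(w)=\min\{w,\,M_\alpha-w,\,1\}.$$
We claim that
$$J_\alpha(w)\ge P_0\,\ell_\alpha(w)^{1/p}\quad(0<w<M_\alpha),\qquad P_0:=\lambda I(1),\tag{4.1}$$
where $\lambda=1$ in case (+) and $\lambda=(R-3)/(R+\operatorname{diam}E)$ in case (0).

In case (+) we have $M_\alpha=M$, and Lemma 4(a) gives $J_\alpha\ge I$. The claim follows from the concavity and symmetry of $I^p$.

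In case (0), (2.6) shows that the shortened needle starts in $\overline E$. It ends in $\overline B$, so $D_\alpha\le R+\operatorname{diam}E$. The function $J_\alpha^p$ is concave, because its derivative at $W_\alpha(t)$ is $N(h_\alpha^{1/(N-1)})'(t)$. Hence $J_\alpha(w')\le J_\alpha(w)(w'/w)^{1/p}$ for $w'\ge w$. Since $M\ge R^N$, for $w\le3$ we get
$$R+\operatorname{diam}E\ \ge\int_w^M\frac{dw'}{J_\alpha(w')}\ \ge\frac{I(w)}{J_\alpha(w)}\,(R-3).$$
Thus
$$J_\alpha\ge\lambda I\quad\text{on }(0,3].\tag{4.2}$$
The same argument applies from the other end of the needle, and concavity then gives (4.1).

Fix $R$ so large that $P(E)\le(1+\delta)P_0$. In both cases, (2.7) shows that the numbers $\delta_\alpha=P_\alpha(E)/P_0-1$ satisfy
$$\int\delta_\alpha\,dq\le\delta.\tag{4.3}$$

### Step 2. A single needle

**Lemma 6.** We have $\delta_\alpha\ge0$. If $\delta_\alpha\le c$, then $E_\alpha$ has a boundary point $t_\alpha$ with the following properties.

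1. The set $E_\alpha\Delta(0,t_\alpha)$ has $h_\alpha dt$-measure at most $C\delta_\alpha$.
2. $(1-C\delta_\alpha)P_0\le h_\alpha(t_\alpha)\le(1+C\delta_\alpha)\,\lambda I(W_\alpha(t_\alpha))$.
3. $t_\alpha-t\ge1-C(W_\alpha(t)+\delta_\alpha)^{1/N}$ for $0\le t\le t_\alpha$.

*Proof.* Let $F=W_\alpha(E_\alpha)\subset(0,M_\alpha)$. Its length is $1$, and its complement has length at least $1$. By (4.1),
$$\sum_{w\in\partial F}\ell_\alpha(w)^{1/p}\le1+\delta_\alpha,\tag{4.4}$$
where $\partial F$ is the boundary within $(0,M_\alpha)$.

Let $a$ and $b$ be the largest values of $\ell_\alpha$ on $\partial F\cap(0,M_\alpha/2]$ and on $\partial F\cap(M_\alpha/2,M_\alpha)$, with value $0$ for an empty set. Then $a+b\ge1$. Indeed, otherwise the interval $(a,M_\alpha-b)$ would have length greater than $M_\alpha-1$ and contain no boundary point, which is impossible. So (4.4) gives $\delta_\alpha\ge0$.

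Let $\delta_\alpha$ be small and put $s=\min\{a,b\}$. By (4.4) we have $s<1/2$, and
$$1+\delta_\alpha\ge s^{1/p}+(1-s)^{1/p}\ge2^{1/N}s+1-s.$$
Hence $s\le C\delta_\alpha$, and some $w_*\in\partial F$ has $\ell_\alpha(w_*)\ge1-C\delta_\alpha$. By (4.4), all other boundary points lie within $C\delta_\alpha$ of $0$ or $M_\alpha$.

Thus, up to a set of length $C\delta_\alpha$, the set $F$ equals either $(0,w_*)$ or $(w_*,M_\alpha)$. But (2.6) and $\int f\,dm_\alpha=0$ give
$$|F\cap(w_*,M_\alpha)|\le(M_\alpha-w_*)/M\le(M_\alpha-w_*)/2,$$
which excludes the second alternative. So (1) holds with $t_\alpha=W_\alpha^{-1}(w_*)$, and $|w_*-1|\le C\delta_\alpha$.

The lower bound in (2) follows from (4.1). The upper bound follows from $h_\alpha(t_\alpha)\le(1+\delta_\alpha)P_0$ and $I(w_*)\ge(1-C\delta_\alpha)I(1)$.

In case (+), (3) follows from (2), Lemma 4(b) and the Hölder continuity of $V^{-1}$. The constants are independent of $v$, because in the original scale $r_v$ is comparable to $v^{1/N}$.

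In case (0), the function $J_\alpha^p-(\lambda I)^p$ is concave, and it is nonnegative on $(0,3]$ by (4.2). At $w_*\le2$ it is at most $C\delta_\alpha$, so it is at most $3C\delta_\alpha$ on $(0,w_*]$. Therefore $J_\alpha(w)\le I(w+C\delta_\alpha)$ on that interval, and
$$t_\alpha-t=\int_{W_\alpha(t)}^{w_*}\frac{dw}{J_\alpha(w)}\ge(w_*+C\delta_\alpha)^{1/N}-(W_\alpha(t)+C\delta_\alpha)^{1/N}.$$
This gives (3). ∎

### Step 3. A region with almost no perimeter

Each level set of $\varphi$ meets each needle at most once, so it meets $E$ in a null set. We can therefore choose $s$ so that
$$A=E\cap\{\varphi\le s\}\quad\text{has measure}\quad m(A)=\delta.$$
Let $A^r$ denote the open $r$-neighborhood of $A$.

**Proposition 7.** For $0<\eta<1$,
$$P(E;A^{1-\eta})\le C\min\{1,\ \delta\,\eta^{-N}\}.$$

*Proof.* Call $\alpha$ *good* if $m_\alpha(A)+\delta_\alpha\le c_1\eta^N$, where $c_1=c_1(N)$ is small. By (4.3) and Markov's inequality, the other indices have $q$-measure at most $C\delta\eta^{-N}$.

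Let $\alpha$ be good, and put $t=\max\{0,\,s-\varphi(\gamma_\alpha(0))\}$. The trace of $A$ on the needle is $E_\alpha\cap(0,t]$. By Lemma 6(1) we have $t<t_\alpha$ and $W_\alpha(t)\le m_\alpha(A)+C\delta_\alpha$. By Lemma 6(3),
$$\varphi(\gamma_\alpha(t_\alpha))\ge s+t_\alpha-t\ge s+1-Cc_1^{1/N}\eta>s+1-\eta .$$

Apply (2.7) to $U=\{\varphi>s+1-\eta\}$. Using Lemma 6(2),
$$P(E;U)\ge\int_{\text{good}}(1-C\delta_\alpha)P_0\,dq\ge(1-C\delta\eta^{-N})P_0 .$$
Since $\varphi$ is 1-Lipschitz, $A^{1-\eta}$ is disjoint from $U$. The result follows from $P(E)\le(1+\delta)P_0\le C$. ∎

### Step 4. The ball

*Choice of the center.* Let $0<r_0<1/6$, and let $\{x_i\}$ be a maximal $r_0$-separated subset of $A$. The balls $B_{r_0}(x_i)$ cover $A$. The balls $B_{3r_0}(x_i)$ lie in $A^{1/2}$, and by doubling their overlap is bounded in terms of $N$ alone.

Suppose that $E$ fills at most half of each $B_{r_0}(x_i)$. Then (2.4) and Proposition 7 give
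$$\delta=m(A)\le\sum_im(E\cap B_{r_0}(x_i))\le Cr_0\,P(E;A^{1/2})\le Cr_0\,\delta,$$
with $C$ independent of $r_0$. Fix $r_0=r_0(N)$ so small that this is false. Then $E$ fills more than half of $B_{r_0}(o)$ for some $o\in A$. Using (2.4) again,
$$m(B_{r_0}(o)\setminus E)\le C\delta.\tag{4.5}$$

*Growth of the ball.* For $r\in[r_0,1]$ put $\mu(r)=m(E\cap B_r(o))$ and $\zeta(r)=V^{-1}(\mu(r))\le1$. By (2.1) and (4.5),
$$\mu(r_0)\ge V(r_0)-C\delta\ge V(r_0)/2 .$$
Hence $\zeta$ is Lipschitz, $I(\mu)\ge c$, and $\zeta(r_0)\ge r_0-C\delta$. By (1.1) and (2.3), for a.e. $r$,
$$\zeta'(r)=\frac{\mu'(r)}{I(\mu(r))}\ge1-C\,P(E;B_r(o)).$$
We have $B_r(o)\subset A^r$ and $\int_0^1\min\{1,\delta\eta^{-N}\}\,d\eta\le p\,\delta^{1/N}$. So Proposition 7 gives
$$1\ge\zeta(1)\ge\zeta(r_0)+1-r_0-C\delta^{1/N}.$$

This has two consequences. First, $\zeta(1)\ge1-C\delta^{1/N}$, so $\mu(1)\ge1-C\delta^{1/N}$. Second, $\zeta(r_0)\le r_0+C\delta^{1/N}$. With (4.5) and (2.1), the latter yields
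$$m(B_1(o))\le\frac{m(B_{r_0}(o))}{V(r_0)}\le1+C\delta^{1/N}.$$
Therefore
$$m(E\Delta B_1(o))=1+m(B_1(o))-2\mu(1)\le C\delta^{1/N}.$$
Finally let $\delta\downarrow\delta(E)$. The centers lie in the bounded set $E$, so a subsequence converges. The estimate passes to the limit because spheres are null.

### Step 5. The remaining cases

We return to the original scale.

*Unbounded $E$ in case (0).* Since $m(E)<\infty$, (2.3) provides radii $R_j\to\infty$ such that $E_j=E\cap B_{R_j}(x_0)$ satisfies $\limsup\delta(E_j)\le\delta(E)$. Apply the bounded case to $E_j$. If $c_N$ is small, then for large $j$ the resulting balls contain at least half of the measure of $E$. Their radii converge to $r_v$, so their centers stay bounded, and we can pass to the limit.

*The range $v>1/2$ in case (+).* Apply Steps 1 and 2 to $X\setminus E$, which has the same deficit as $E$. The needles cover $X$ up to a null set. Normalize the $m_\alpha$ to be probability measures; then $q$ is a probability measure and $\int\delta_\alpha dq\le\delta(E)$. Let $\varepsilon_\alpha$ and $\rho_\alpha$ be as in Lemma 4.

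Lemma 5 for the reversed needles, together with Lemma 4(a), gives a point $o$ with
$$|d(o,\gamma_\alpha(t))-(\pi-\rho_\alpha(t))|\le C\varepsilon_\alpha .$$
Suppose $\delta_\alpha\le c$. Lemmas 4(a) and 6(2) give $\varepsilon_\alpha^N\le C\delta_\alpha$. By Lemma 6(1), the trace of $E$ differs from $\{\pi-\rho_\alpha<r_v\}$ by measure at most $C\delta_\alpha$. Since the law of $\rho_\alpha$ has bounded density,
$$m_\alpha(E\Delta B_{r_v}(o))\le C\delta_\alpha^{1/N}.$$
This bound is trivial when $\delta_\alpha>c$. Integrating and applying Jensen's inequality completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Put $\kappa=\sqrt{N+1}$ and $\delta=\delta(u)$. We may assume $\delta\le1$.

On $([0,\pi],d\sigma)$, the operator $w\mapsto-w''-(N-1)\cot t\;w'$ has eigenvalues $k(k+N-1)$, $k\ge0$. Its eigenfunctions are the Gegenbauer polynomials in $\cos t$. The normalized eigenfunction for $k=1$ is $\kappa\cos t$.

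Let $w$ be Lipschitz, with $\int w\,d\sigma=0$ and $\int w\cos\,d\sigma\ge0$. Put $b=\|w\|_{L^2(\sigma)}$. Then
$$\|w-b\kappa\cos\|_{L^2(\sigma)}^2+\|w'+b\kappa\sin\|_{L^2(\sigma)}^2\le C\Big(\int w'^2d\sigma-Nb^2\Big).\tag{5.1}$$
To see this, write $w=a\kappa\cos+w_\perp$ orthogonally, where $a\ge0$. We have $\|w_\perp'\|^2\ge(2N+2)\|w_\perp\|^2$. So the bracket in (5.1), which equals $\|w_\perp'\|^2-N\|w_\perp\|^2$, is at least $\frac12\|w_\perp'\|^2$. Together with $0\le b-a\le\|w_\perp\|$, this gives (5.1).

Rearrangement was used in [FV] to control the distribution of $u$. By keeping the remainder in the Pólya–Szegő inequality, we also control the gradient.

**Lemma 8.** The function $G=\sqrt{u^2+|\nabla u|^2}$ satisfies $\|G-\kappa\|_{L^2(m)}^2\le C\delta$.

*Proof.* Let $U$ be the nonincreasing function on $[0,\pi]$ whose law under $d\sigma$ is $u_\#m$. It is continuous, because $u_\#m$ has connected support. For $0<a<b<\pi$, apply (2.2) and (1.1) with $\phi=1_{(U(b),U(a))}$. This gives
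$$(U(a)-U(b))\min_{[a,b]}\sigma\le\operatorname{Lip}(u)\,(V(b)-V(a)).$$
Letting $b-a\to0$ shows that $U$ is Lipschitz.

The derivative $U'$ vanishes on the intervals where $U$ is constant, and $U$ is injective outside them. So there is a bounded Borel function $\beta\ge0$ with $\beta(U)=|U'|$ a.e. Apply (2.2) and (1.1) with $\phi=\beta$, and substitute $s=U(r)$:
$$\int\beta(u)|\nabla u|\,dm\ge\int\beta(s)\,I(m(\{u>s\}))\,ds=\int U'^2d\sigma=\int\beta(u)^2dm .$$
Expanding the square, we obtain
$$\int(|\nabla u|-\beta(u))^2dm+\Big(\int U'^2d\sigma-N\Big)\le\delta .$$

Since $U$ is nonincreasing with mean zero, $\int U\cos\,d\sigma\ge0$. So (5.1) applies with $b=1$. In particular the bracket is nonnegative, and $(U,|U'|)$ is within $C\sqrt\delta$ of $\kappa(\cos,\sin)$ in $L^2(\sigma)$.

The pair $(u,\beta(u))$ has the same law as $(U,|U'|)$. Hence $\sqrt{u^2+\beta(u)^2}$ is within $C\sqrt\delta$ of $\kappa$ in $L^2(m)$. It is also within $\sqrt\delta$ of $G$. ∎

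Now localize $f=u$. Normalize the $m_\alpha$ to be probability measures, so that $q$ has mass at most one. Let $Z=X\setminus T$, where $u=0$ a.e. Let $\varepsilon_\alpha,\rho_\alpha$ be as in Lemma 4, and let $o$ be the point given by Lemma 5. Put
$$b_\alpha=\|u\|_{L^2(m_\alpha)},\qquad e_\alpha=\int|\nabla u|^2dm_\alpha-Nb_\alpha^2 .$$
Then
$$\delta=\int e_\alpha\,dq+\int_Z|\nabla u|^2dm.\tag{5.2}$$

*Shape on each needle.* The function $w_\alpha=u\circ\gamma_\alpha\circ\rho_\alpha^{-1}$ is Lipschitz, has mean zero, and has norm $b_\alpha$ in $L^2(\sigma)$. By (2.6),
$$\int w_\alpha\cos\,d\sigma=\int_0^\pi\sin r\,\Big(\int_0^rw_\alpha\,d\sigma\Big)dr\ge0 .$$
By Lemma 4(a), $\int|\nabla u|^2dm_\alpha\ge(1+c\varepsilon_\alpha^N)\int w_\alpha'^2d\sigma$. Hence (5.1) gives
$$\|w_\alpha-b_\alpha\kappa\cos\|^2_{L^2(\sigma)}+b_\alpha^2\,\varepsilon_\alpha^N\le Ce_\alpha .\tag{5.3}$$
In particular $e_\alpha\ge0$.

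*The amplitudes.* We have $\|G\|^2_{L^2(m_\alpha)}=\kappa^2b_\alpha^2+e_\alpha$. Therefore
$$\kappa\,|b_\alpha-1|\le\sqrt{e_\alpha}+\|G-\kappa\|_{L^2(m_\alpha)}.$$
Put $\tau_\alpha=e_\alpha+(b_\alpha-1)^2$. Lemma 8 and (5.2) give
$$\int\tau_\alpha\,dq\le C\delta .$$
On $Z$ we have $G=|\nabla u|$ a.e., so
$$\kappa^2m(Z)\le2\int_Z(G-\kappa)^2dm+2\int_Z|\nabla u|^2dm\le C\delta .$$

*Conclusion.* Since $1\le2b_\alpha^2+2(b_\alpha-1)^2$ and $\varepsilon_\alpha\le\pi$, (5.3) gives $\varepsilon_\alpha^N\le C\tau_\alpha$. By Lemmas 4(a) and 5, $|d(o,\gamma_\alpha(t))-\rho_\alpha(t)|\le C\varepsilon_\alpha$. Using (5.3) once more,
$$\|u-\kappa\cos d(o,\cdot)\|^2_{L^2(m_\alpha)}\le C(\tau_\alpha+\varepsilon_\alpha^2)\le C\big(\tau_\alpha+\tau_\alpha^{\min\{1,2/N\}}\big).$$
Integrate in $\alpha$, apply Jensen's inequality, and add the contribution of $Z$, which is at most $C\delta$. This proves Theorem 2. ∎

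## 6. Proof of Theorem 3

In this section constants may depend on $N$ and $v$.

### Part (a)

Let $X=[\varepsilon,\pi-\varepsilon]$, with the normalized restriction of $d\sigma$. The initial interval $E=[\varepsilon,r]$ of measure $v$ has $r=r_v+O(\varepsilon^N)$ and $\delta(E)=O(\varepsilon^N)$. A ball of radius $r_v$ centered in $X$ either contains $(r,r_v+\varepsilon)$ or misses $[\varepsilon,r_v/2]$. So it differs from $E$ by measure at least $c\varepsilon$. In case (0), argue in the same way on $[\varepsilon,\infty)$ with the measure $Nt^{N-1}dt$.

On $[\varepsilon,\pi-\varepsilon]$, the normalized multiple $u$ of $\cos t$ has $\delta(u)=O(\varepsilon^N)$. For $x\in X$,
$$\cos|t-x|=\cos x\cos t+\sin x\sin t,\qquad \sin x\ge\sin\varepsilon .$$
Since $\sin t$ is orthogonal to $\cos t$, the distance in Theorem 2 is at least $c\varepsilon$. So the exponent cannot exceed $1/N$.

On $[0,\pi]$, normalize $\cos t+\varepsilon\big(\cos^2t-\frac1{N+1}\big)$. This function has deficit $O(\varepsilon^2)$, and its distance from the span of $\cos t$ and $\sin t$ is at least $c\varepsilon$. So the exponent cannot exceed $1/2$.

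### Part (b)

*A convex polytope.* Write points of $S^n$ as $y=(y_0,y')$ with $y'=(y_1,\dots,y_n)$. Let $t=\arccos y_0$ be the distance from the pole $e_0$. Put
$$\Omega=\Omega_\varepsilon=\{y\in S^n:\ y_1,\dots,y_n\ge0,\ \ y_1+\dots+y_n\ge\varepsilon|y_0|\},$$
with normalized volume $m_\Omega$. This is a convex polytope in an open hemisphere. It differs from $\Omega_0$ only within distance $C\varepsilon$ of $\pm e_0$, and every $x\in\Omega$ has $|x'|\ge c\varepsilon$.

The law of $t$ has density $(1+O(\varepsilon^n))\sigma$ on $[C\varepsilon,\pi-C\varepsilon]$. Choose $\bar r=r_v+O(\varepsilon^n)$ with $m_\Omega(\{t<\bar r\})=v$. The density of $t$ is continuous at $\bar r$, with value $(1+O(\varepsilon^n))I(v)$. The function $y_0$ has mean zero, and
$$\int(1-y_0^2)\,dm_\Omega\Big/\int y_0^2\,dm_\Omega=n+O(\varepsilon^n).$$

We claim that for all $x\in\Omega$, $a\in\mathbb R$ and $r\ge0$,
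$$\|y_0-a\cos d(x,\cdot)\|_{L^2(m_\Omega)}\ge c\varepsilon,\qquad m_\Omega(\{t<\bar r\}\,\Delta\,B_r(x))\ge c\varepsilon.\tag{6.1}$$

For the first inequality, note that $\cos d(x,y)=x\cdot y$. The coordinate functions are linearly independent on a fixed open subset of $\Omega$. So the norm is at least $c|e_0-ax|\ge c|x'|\ge c\varepsilon$.

For the second, suppose that the symmetric difference is $o(\varepsilon)$ along a sequence $\varepsilon\to0$. Any limit of the balls agrees with $\{t<r_v\}$ in $\Omega_0$, so $x\to e_0$ and $r\to r_v$. In polar coordinates $(t,\omega)$ about $e_0$, the implicit function theorem shows that $\partial B_r(x)$ is the graph
$$t=r+x'\cdot\omega+O(|x'|^2),\qquad\omega\in S^{n-1}.$$
Since $n\ge2$, the functions $1,\omega_1,\dots,\omega_n$ are linearly independent on the positive orthant of $S^{n-1}$. Hence the symmetric difference is at least $c(|r-\bar r|+|x'|)-C|x'|^2\ge c\varepsilon$. This contradiction proves (6.1).

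*Smoothing the double.* Fix $\varepsilon$ and regard $S^n$ as an equator of $S^{n+1}$. Central projection identifies the hemisphere $\{y_1+\dots+y_n>0\}$ of $S^{n+1}$ with $\mathbb R^n\times\mathbb R$, and it preserves geodesics and convexity. In this chart $\Omega$ is a compact polytope $\{\xi: L_i(\xi)\le0\text{ for all }i\}\times\{0\}$, with $L_i$ affine. For large $j$ let
$$\Sigma_j=\Big\{(\xi,z):\ \sum_ie^{jL_i(\xi)}+j^2z^2=1\Big\}.$$
This is a smooth closed convex hypersurface of $S^{n+1}$, so $\sec\ge1$ by the Gauss equation.

The hypersurface consists of two sheets $z=\pm z_j(\xi)$, lying over convex sets that exhaust the interior of $\Omega$. The function $z_j$ is concave and $0\le z_j\le1/j$. Its variation along any segment is therefore at most $2/j$. This has two consequences as $j\to\infty$.

- On each sheet, the intrinsic distance of $\Sigma_j$ differs by $O(1/j)$ from the distance between the projections to $\Omega$. For the upper bound, lift a segment. For the lower bound, use the ambient distance.
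- Integration along coordinate lines gives $\int|\nabla z_j|=O(1/j)$. So the volume measure of each sheet, projected to $\Omega$, converges in total variation to the volume of $\Omega$.

On $\Sigma_j$, the ambient function $t=\arccos y_0$ is 1-Lipschitz and $|\nabla y_0|^2\le1-y_0^2$. Let $u_j$ be $y_0$, centered and normalized. Then $\limsup_j\delta(u_j)\le C\varepsilon^n$.

Apply (2.2) to $t$ on short intervals just below $\bar r$. This gives $s_j\to\bar r$ with $m(\{t<s_j\})\le v$ and
$$\limsup_jP(\{t<s_j\})\le(1+C\varepsilon^n)I(v).$$
Add a small geodesic ball to obtain a set $E_j$ of measure exactly $v$. The radius of this ball tends to zero by (2.1), and its perimeter tends to zero by Bishop's comparison. So $\limsup_j\delta(E_j)\le C\varepsilon^n$.

Now take any points $x_j\in\Sigma_j$. Along a subsequence, the distance from $x_j$, restricted to a sheet containing $x_j$, converges uniformly to the distance from a point of $\Omega$. That sheet carries half of the volume. Hence for large $j$ both bounds in (6.1) hold for $u_j$ and $E_j$, with a smaller $c$ independent of $\varepsilon$. This proves the compact statement.

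*The noncompact case.* Take
$$\Omega=\{y\in\mathbb R^n:\ y_i\ge0,\ y_1+\dots+y_n\ge\varepsilon\},\qquad t=|y|,\qquad\bar r=1,$$
and define $\Sigma_j\subset\mathbb R^{n+1}$ by the same formula. It is smooth, complete and convex, so $\sec\ge0$.

The base of each sheet lies in the orthant and contains a translate of it. Over a ball of radius $R$, the area of a sheet exceeds that of its base by $O(R^{n-1}/j)$. Hence $\theta=2^{1-n}\omega_n$ for every $j$, where $\omega_n$ is the volume of the Euclidean unit ball.

As above, we find sets $E_j=\{t<s_j\}$ with $s_j\to1$, $m(E_j)\to\theta-O(\varepsilon^n)$ and $\limsup P(E_j)\le n\theta$. Thus $\limsup\delta(E_j)\le C\varepsilon^n$.

By (2.1), balls close in measure to these sets have bounded radii and centers. The proof of the second bound in (6.1) applies with the graph $t=r+x\cdot\omega+O(|x|^2)$, and the bound transfers to $\Sigma_j$ as before. ∎
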